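\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Cd}{\overline{C^*}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\dft}{\operatorname{def}}

\title[The structure of convex projective four-manifolds]{Walls, faces and the structure of convex projective four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Benoist's structure theorem for three-dimensional divisible convex domains to dimension four, with no topological assumption. Every closed, indecomposable, convex projective $4$-manifold contains a canonical finite family of closed totally geodesic hypersurfaces, each virtually a $3$-torus or the product of a surface and a circle. They account for all the two-dimensional faces of the domain. Together with finitely many flat tori and Klein bottles, they also account for its properly embedded triangles, boundary segments and non-smooth boundary points. In every dimension $n\geq3$, we show that decomposable hyperplane sections are periodic and that faces of dimension $n-2$ are divisible.
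\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the way in which a closed convex projective manifold can fail to be strictly convex.

Throughout, $\Omega\subset\RP^n$ is a properly convex open set and $\Gamma$ is a torsion-free group that \emph{divides} it: $\Gamma$ is a discrete group of projective automorphisms of $\Omega$, and $M=\Omega/\Gamma$ is compact. We always assume that $n\geq3$ and that $\Omega$ is \emph{indecomposable}, that is, not a join of smaller domains.

A \emph{section} of $\Omega$ is its non-empty intersection with a projective subspace. A section is \emph{periodic} if its stabiliser in $\Gamma$ acts cocompactly on it. By \emph{triangles} and \emph{tetrahedra} we mean sections that are open simplices of dimension two and three; these are often called properly embedded simplices.

Benoist \cite{B4} described the case $n=3$ completely. The triangles are periodic, they form finitely many orbits, and every segment of $\partial\Omega$ lies in the boundary of one of them. Their images in $M$ give the JSJ decomposition, whose pieces are hyperbolic.

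Riolo, Seppi and Slavich \cite{RSS} recently extended the last assertion to $n=4$, for manifolds that are assumed to have a geometric decomposition. As they point out, many of the known examples have none. Our goal is a structure theorem that applies to all of them.

\subsection{Dimension four}
We call \emph{wall} a decomposable section of codimension one. A \emph{cluster} is a class of the equivalence relation on walls generated by having non-empty intersection. The closure of a cluster is the closure in $\RP^n$ of the union of its walls. For $n=4$, a \emph{cone} is a wall that is the join of a point and a strictly convex plane domain.

\begin{thm}\label{thm:four}
Let $\Gamma$ divide an indecomposable domain $\Omega\subset\RP^4$.
\begin{enumerate}
\item Every wall is a tetrahedron or a cone. The walls are periodic and form finitely many orbits. Their stabilisers are virtually $\Z^3$ and $\Z\times\pi_1(\Sigma)$ respectively, where $\Sigma$ is a closed hyperbolic surface.
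\item If two distinct walls meet, then both are cones and their intersection is a periodic triangle. No three distinct walls meet pairwise.
\item Every two-dimensional face of $\Omega$ is a face of a wall. In particular it is a triangle or a strictly convex divisible domain.
\item There is a finite union of orbits of periodic triangles, called \emph{isolated}, such that the three sides of any other triangle lie in the boundaries of walls of a single cluster.
\item Every segment of $\partial\Omega$, and every point at which $\partial\Omega$ is not $C^1$, lies in the closure of an isolated triangle or of a cluster.
\end{enumerate}
\end{thm}

The walls thus project to a canonical, closed, totally geodesic, immersed hypersurface of $M$. Its only singularities are transverse double tori and Klein bottles.

All three kinds of section occur. Isolated triangles appear in the Dehn fillings of \cite{CLM2,LMR}, tetrahedra in the manifolds of \cite{CLM1,RSS}, and cones in those of Blayac and Viaggi \cite{BV}. By the theorem, this list is complete.

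\begin{cor}\label{cor:group}
In the setting of Theorem \ref{thm:four}, let $\mathcal H$ be the collection of the stabilisers of the walls and of the isolated triangles. It consists of finitely many conjugacy classes, and:
\begin{enumerate}
\item every subgroup of $\Gamma$ isomorphic to $\Z^2$ is contained in a member of $\mathcal H$;
\item $\Gamma$ is hyperbolic relative to $\mathcal H$ if and only if no two distinct cones meet.
\end{enumerate}
\end{cor}

\subsection{Walls in arbitrary dimension}
The first half of the argument works in every dimension. Note that a proper face of an indecomposable divisible domain has dimension at most $n-2$ (see Lemma \ref{lem:defect}).

\begin{thm}\label{thm:walls}
Let $\Gamma$ divide an indecomposable domain $\Omega\subset\RP^n$, $n\geq3$.
\begin{enumerate}
\item The walls form a locally finite family in $\Omega$. They are periodic and form finitely many orbits.
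\item Every face of dimension $n-2$ spans a wall together with a unique point of $\partial\Omega$, and this wall is the join of the face and the point. These faces are divisible and form finitely many orbits.
\end{enumerate}
\end{thm}

For $n=3$ this is the periodicity part of Benoist's theorem. For the walls that are simplices, the first item is due to Bobb \cite{Bobb}.

\subsection{The proof of Theorem \ref{thm:walls}}
A wall is a join of two factors, and each factor turns out to be a face of $\Omega$. We first show that either factor determines the other. Otherwise an open piece of the boundary of $\Omega$, or of its dual, would be ruled by segments, and this is excluded by a theorem of Blayac \cite{Bla}.

Given two distinct walls that are very close, we then travel towards one factor until they come apart. In the limit we find two distinct walls with a common factor, which is impossible. Hence the walls are locally finite. Finally, by Benz\'ecri's rescaling method \cite{Benz}, the domain looks more and more like a wall as we approach a face of dimension $n-2$. Local finiteness forces this wall to be eventually the same.

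\subsection{The proof of Theorem \ref{thm:four}}
The same scheme applies to triangles, but they are not locally finite, because a cone contains a continuum of them. If two nearby triangles come apart, the limit is now a triangle with a side in a two-dimensional face, hence in the boundary of a cone. We say that such a triangle is \emph{attached} to the cone.

The main step is to show that being attached is an open condition. This is where the dimension matters. A failure of openness would produce three pairwise intersecting cones, and $\RP^4$ has no room for them.

\subsection{Related work and questions}
Islam and Zimmer \cite{IZ2,IZ3} and Weisman \cite{W} obtained analogues of Benoist's theorem in all dimensions, starting from the hypothesis that $\Gamma$ is relatively hyperbolic or that its simplices are isolated. We make no such hypothesis, and we use \cite{W} only for Corollary \ref{cor:group}. The device in Proposition \ref{prop:isolated}, which turns a large ball into a half-plane, comes from the study of expansive actions by Boyle and Lind \cite{BL}. Other recent results valid for all closed convex projective $4$-manifolds, due to Tamburelli, concern the Euler characteristic \cite{T1} and the simplicial volume \cite{T2}.

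We do not decide here whether two cones can meet. When they do not, each cluster is a single wall, and items (4) and (5) of Theorem \ref{thm:four} take the same form as in dimension three. We also make no claim on the geometry of the complement of the walls. It need not be hyperbolic, since there are non-hyperbolic examples with no walls at all \cite{K}. Two further questions are natural.
\begin{enumerate}
\item Is every face of a divisible convex domain divisible? By Theorem \ref{thm:walls} the answer is yes for $n\leq4$.
\item Is the stabiliser of a cluster convex cocompact?
\end{enumerate}

\subsection*{Structure of the paper}
Section \ref{sec:prel} fixes the notation and recalls the results that we use. Theorem \ref{thm:walls} is proved in Section \ref{sec:walls}. Items (1)--(3) of Theorem \ref{thm:four} are proved in Section \ref{sec:cones} and item (4) in Section \ref{sec:triangles}. Item (5) and Corollary \ref{cor:group} are proved in Section \ref{sec:segments}.

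\section{Preliminaries}\label{sec:prel}

\subsection{Orders and norms}
Write $\Omega=\PP(C)$, where $C$ is an open convex cone in a vector space $V$ of dimension $N=n+1$. We lift $\Gamma$ to $\mathrm{GL}(V)$ so that it preserves $C$. The group $G=\R_{>0}\cdot\Gamma$ acts cocompactly on $C$.

Let $C^*\subset V^*$ be the open dual cone. The group $\Gamma$ also divides $\Omega^*=\PP(C^*)$. This domain is indecomposable, and it is symmetric only if $\Omega$ is. Every statement that we prove for $\Omega$ therefore holds for $\Omega^*$.

We write $u\leq v$ when $v-u\in\Cb$, and we call a linear map \emph{positive} if it sends $\Cb$ into $\Cb$. Each $y\in C$ defines a norm
\[
\|v\|_y=\inf\{s>0 : -sy\leq v\leq sy\}.
\]
These norms are $G$-equivariant and continuous in $y$. If $y\leq y'$, then $\|\cdot\|_{y'}\leq\|\cdot\|_y$. On a subspace $U$ containing $y$, the cone $\Cb\cap U$ and the norm $\|\cdot\|_y$ determine each other. By the Hahn--Banach theorem, a linear form on such a subspace $U$ that is non-negative on $\Cb\cap U$ extends to an element of $\Cd$.

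From now on, a \emph{face} is a closed face of $\Cb$ other than $\{0\}$ and $\Cb$, and its dimension is that of its linear span. A vector is \emph{extreme} if it spans a face. When no confusion can arise, we identify an extreme vector with its positive multiples and with the corresponding point of $\partial\Omega$. The \emph{dual face} and the \emph{defect} of a face $F$ are
\[
F^\perp=\{\varphi\in\Cd:\varphi|_F=0\},\qquad \dft F=N-\dim F-\dim F^\perp\geq0 .
\]

\subsection{Known results}

\begin{fact}[Vey \cite{Vey}, Benoist \cite{B2}]\label{fact:vey}
Let a group divide $\PP(C_1\oplus\dots\oplus C_k)$, where each $C_i$ is indecomposable. Then each $\PP(C_i)$ is divisible. A finite-index subgroup preserves each $C_i$, acts irreducibly on its span, and contains a cocompact lattice of the projectivised group of independent positive homotheties of the $C_i$.
\end{fact}

We also recall that an indecomposable divisible plane domain is strictly convex with $C^1$ boundary \cite{Benz}.

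\begin{fact}[Blayac \cite{Bla}]\label{fact:blayac}
If $\Omega$ is not symmetric, the attracting fixed points of the proximal elements of $\Gamma$ are dense in $\partial\Omega$.
\end{fact}

This rests on Zimmer's rank rigidity theorem \cite{Z}. The attracting point of a proximal element $\gamma$ is extreme: if it were interior to a segment, the iterates of $\gamma^{-1}$ would stretch that segment to a full line in $\Cb$. So in the non-symmetric case the extreme points are dense in $\partial\Omega$.

Finally, we use two standard facts.
\begin{itemize}
\item A $\Gamma$-invariant, locally finite family of sections has finitely many orbits. Any non-empty finite intersection of its members is cocompact under the intersection of their stabilisers.
\item If two sequences in $\Omega$ stay at bounded Hilbert distance and converge to points of $\partial\Omega$, then these points are equal or are joined by a segment of $\partial\Omega$.
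\end{itemize}

\subsection{Rescaling at a face}
The next lemma is a form of Benz\'ecri's method \cite{Benz}.

Fix a face $F$ and a point $f$ of its relative interior, and let $Z\supset\spn F$ be the common kernel of $F^\perp$. Let $E$ be a subspace with $E\cap Z=0$ that contains a point $o\in C$. Set
\[
U=\spn F\oplus E,\qquad Q=\{v\in E:\varphi(v)\geq0\text{ for all }\varphi\in F^\perp\}.
\]
The cone $Q$ contains no line, and $o$ is in its interior. For $0<s\leq1$, let $a_s\in\mathrm{GL}(U)$ be the identity on $\spn F$ and multiplication by $s$ on $E$. Put $y_s=a_s(f+o)=f+so\in C$.

\begin{lemma}\label{lem:zoom}
Let $s_k\to0$. After passing to a subsequence, there are $g_k\in G$ such that $g_ka_{s_k}$ converges to an injective linear map $\iota\colon U\to V$ with $\iota(f+o)\in C$ and $\iota^{-1}(\Cb)=F\oplus Q$.
\end{lemma}

\begin{proof}
We claim that the cones $a_s^{-1}(\Cb\cap U)$ converge to $F\oplus Q$ as $s\to0$.

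Suppose that $u_k+s_kv_k\in\Cb$, with $u_k\to u$ in $\spn F$ and $v_k\to v$ in $E$. Then $u\in\Cb\cap\spn F=F$. Evaluating the elements of $F^\perp$ gives $v\in Q$.

Conversely, let $u$ and $v$ be in the relative interiors of $F$ and $Q$. Suppose that $u+s_kv\notin C$ for some sequence $s_k\to0$. Choose unit vectors $\varphi_k\in\Cd$ with $\varphi_k(u+s_kv)\leq0$. Then $\varphi_k(v)\leq0$ and $\varphi_k(u)\to0$. A limit of the $\varphi_k$ is a non-zero $\varphi\in F^\perp$ with $\varphi(v)\leq0$. This contradicts the choice of $v$ and proves the claim.

It follows that the norms $w\mapsto\|a_sw\|_{y_s}$ on $U$ converge to the norm defined by $F\oplus Q$ at $f+o$. Choose $g_k$ so that, along a subsequence, $g_ky_{s_k}\to y\in C$. The maps $g_ka_{s_k}$ then subconverge to a map $\iota$ that sends $f+o$ to $y$ and is an isometry from this limit norm to $\|\cdot\|_y$. The lemma follows.
\end{proof}

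\section{Walls}\label{sec:walls}

In this section $n\geq3$ is arbitrary, and we prove Theorem \ref{thm:walls}.

\subsection{Splittings}

\begin{lemma}\label{lem:defect}
Every face has defect at least one. If some face has defect one, then $\Omega$ is not symmetric.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:zoom} with $E$ a complement of $Z$, so that $\dim U=N-\dft F$. If $\dft F=0$, then $\iota$ is onto and $C$ is decomposable, which we have excluded.

For the second assertion we use the classification of symmetric cones by Koecher and Vinberg (see \cite[Section 3.3]{RSS}). The faces of the Lorentz cone have defect $N-2\geq2$. In the cone of positive Hermitian matrices of size $m\geq3$ over a division algebra of real dimension $d$, a face of rank $k$ has defect $dk(m-k)\geq2$.
\end{proof}

\begin{defn}
A \emph{splitting} is an ordered pair $\sigma=(\pi_1,\pi_2)$ of non-zero positive idempotents of $V$ such that $\pi_1\pi_2=\pi_2\pi_1=0$, and such that $\Pi=\pi_1+\pi_2$ has rank $N-1$ and fixes a point of $C$.
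\end{defn}

We write $W_i=\pi_i(V)$, $W=W_1\oplus W_2$ and $L=\ker\Pi$. The \emph{factors} of $\sigma$ are the cones $F_i=\Cb\cap W_i$. By positivity $\Cb\cap W=F_1\oplus F_2$, so $\PP(C\cap W)$ is a wall. For $y\in C\cap W$ we write $y_i=\pi_iy$; this is a point of the relative interior of $F_i$. We denote by $F_i^*\subset W_i^*$ the closed dual cone of $F_i$.

\begin{lemma}\label{lem:split}
\leavevmode
\begin{enumerate}
\item Let $W$ be a hyperplane that meets $C$. Every non-trivial decomposition $\Cb\cap W=F_1\oplus F_2$ comes from a unique splitting.
\item The factors of a splitting are faces of defect one. For $\{i,j\}=\{1,2\}$ we have $F_i=\Cb\cap\ker\pi_j$ and $F_i^\perp=\{\chi\circ\pi_j:\chi\in F_j^*\}$.
\item The adjoints $(\pi_1^*,\pi_2^*)$ form a splitting of $C^*$, with factors $F_2^\perp$ and $F_1^\perp$.
\item The space of pairs $(\sigma,y)$ with $y$ in the intersection of $W$ with a given compact subset of $C$ is compact.
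\item There is a constant $\kappa$ such that, for every splitting and all $y\in C\cap W$ and $v\in\Cb$, the inequality $\Pi v\leq y$ implies $v\leq\kappa y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a decomposition as in (1), and let $W_i=\spn F_i$. By Hahn--Banach, every element of $F_2^*$ extends to an element of $\Cd$ that vanishes on $F_1$. So $F_1$ is contained in a face $F$ whose dual restricts onto $F_2^*$, namely the smallest face containing it. We have $\dim F\geq\dim W_1$ and $\dim F^\perp\geq\dim W_2$. By Lemma \ref{lem:defect} both are equalities.

Hence $F=F_1$ has defect one, and restriction is an isomorphism from $\spn F_1^\perp$ to $W_2^*$ that takes $F_1^\perp$ onto $F_2^*$. Its inverse is the adjoint of a positive projection $\pi_2\colon V\to W_2$ that vanishes on $W_1$. Any such projection arises in this way, so it is unique. We define $\pi_1$ symmetrically.

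The set $\Cb\cap\ker\pi_2$ is a face that contains $F_1$ and has the same dual face. By Lemma \ref{lem:defect} again, it equals $F_1$. This proves (1) and (2).

In particular $\Cb\cap L=F_1\cap F_2=\{0\}$. So $\varphi\circ\Pi\in C^*$ for all $\varphi\in C^*$, and (3) follows.

For $y\in C\cap W$ we have $0\leq\pi_iy\leq y$, so $\pi_i$ has operator norm at most one for $\|\cdot\|_y$. Ranks of idempotents are preserved under limits, and this gives (4). Item (5) follows from (4), from cocompactness and from $\Cb\cap L=\{0\}$.
\end{proof}

\begin{lemma}\label{lem:unique}
A splitting is determined by either of its factors.
\end{lemma}

\begin{proof}
Let $\sigma$ and $\sigma'$ satisfy $F_1=F_1'$. The dual splittings have the common factor $F_1^\perp$, and $\dim F_1+\dim F_1^\perp=n\geq3$. Passing to the dual if necessary, we may therefore assume that $\dim F_1\geq2$.

By Lemma \ref{lem:split}(2), $\ker\pi_2=\ker\pi_2'=W_1\oplus L$. Let $\ell$ span $L$, and put $u=\pi_1'\ell\in W_1$.

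Suppose that $u=0$. Then $\pi_1$ and $\pi_1'$ agree on $W_1\oplus L$. Hence $\pi_1'-\pi_1=\pi_1'\pi_2$ and $\pi_1-\pi_1'=\pi_1\pi_2'$. Both maps are positive, so $\pi_1=\pi_1'$. Then $F_2=\Cb\cap\ker\pi_1=F_2'$, and $\sigma=\sigma'$.

Suppose now that $u\neq0$. Since $\dim F_1\geq2$, the boundary of $F_1^*$ spans $W_1^*$. So we can choose $\psi_0\in\partial F_1^*$ with $\psi_0(u)\neq0$. Choose also $\chi_0$ in the interior of $F_2^*$, and consider the map
\[
\Phi\colon W_1^*\times\R\times W_2^*\to V^*,\qquad
\Phi(\psi,t,\chi)=\psi\circ\big((1-t)\pi_1+t\pi_1'\big)+\chi\circ\pi_2 .
\]
The form $\Phi(\psi,t,\chi)$ restricts to $\psi$ on $W_1$ and to $\chi+t\,\psi\circ\pi_1'$ on $W_2$, and it takes the value $t\psi(u)$ at $\ell$. So $\Phi$ is a local diffeomorphism at $(\psi_0,\frac12,\chi_0)$.

Near this point, $\Phi(\psi,t,\chi)\in\Cd$ if and only if $\psi\in F_1^*$. A non-empty open subset of $\partial C^*$ is therefore described by the condition $\psi\in\partial F_1^*$. Each of its points is interior to the segment obtained by varying $t$, and this segment is not radial. So extreme points are not dense in $\partial\Omega^*$, which contradicts Lemma \ref{lem:defect} and Fact \ref{fact:blayac}.
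\end{proof}

\subsection{Local finiteness}

\begin{prop}\label{prop:finite}
A compact subset of $\Omega$ meets only finitely many walls.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{lem:split}(4), there are splittings $\sigma^k\neq\sigma$ converging to $\sigma$, and points $y^k\in C\cap W^k$ converging to $y\in C\cap W$. We may assume that $\dim F_i^k=\dim F_i$ for all $k$. Set
\[
\alpha_k=\max\big\{\|\pi_2y_1^k\|_y,\ \|\pi_2^ky_1\|_{y^k}\big\}.
\]
Then $\alpha_k\to0$. Moreover $\alpha_k>0$. Otherwise $y_1^k\in F_1$, so that $F_1^k\subset F_1$; the dimensions agree, and Lemma \ref{lem:unique} gives $\sigma^k=\sigma$.

We move along the two walls to the points
\[
z_k=y_1+\alpha_ky_2,\qquad z_k'=y_1^k+\alpha_ky_2^k .
\]
For large $k$ we have
\[
\pi_1y_1^k\leq2y_1,\qquad \pi_1y_2^k\leq y_1,\qquad \pi_2y_1^k\leq\alpha_ky_2,\qquad \pi_2y_2^k\leq2y_2 .
\]
Hence $\Pi z_k'\leq3z_k$, and $z_k'\leq3\kappa z_k$ by Lemma \ref{lem:split}(5). Symmetrically, $z_k\leq3\kappa z_k'$. Furthermore,
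\begin{equation}\label{eq:apart}
\|\pi_1\pi_2^kz_k'\|_{z_k}\leq\alpha_k,\qquad
\max\big\{\|\pi_2\pi_1^kz_k'\|_{z_k},\ \|\pi_2^k\pi_1z_k\|_{z_k'}\big\}=1 .
\end{equation}

Choose $g_k\in G$ so that $g_kz_k$ stays in a compact subset of $C$. Then so does $g_kz_k'$. Along a subsequence, the pairs $g_k(\sigma,z_k)$ and $g_k(\sigma^k,z_k')$ converge to pairs $(\bar\sigma,z)$ and $(\bar\sigma',z')$.

The first relation in \eqref{eq:apart} gives $\bar\pi_1\bar\pi_2'z'=0$. So the second factor of $\bar\sigma'$ is contained in that of $\bar\sigma$, and equals it for dimension reasons. By Lemma \ref{lem:unique}, $\bar\sigma=\bar\sigma'$. But then $\bar\pi_2\bar\pi_1'=\bar\pi_2'\bar\pi_1=0$, which contradicts the second relation in \eqref{eq:apart}.
\end{proof}

\subsection{Faces of defect one}

\begin{prop}\label{prop:faces}
Every face $F$ of defect one is a factor of a splitting.
\end{prop}

\begin{proof}
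We use the notation of Lemma \ref{lem:zoom}, with $E$ a complement of $Z$. Then $U$ is a hyperplane. Let $P_1$ and $P_2$ be its projections onto $\spn F$ and $E$. Let $\mathcal S(s,\varepsilon)$ be the set of splittings such that
\[
\|\pi_iu-P_iu\|_{y_s}\leq\varepsilon\|u\|_{y_s}\qquad\text{for all }u\in U\text{ and }i=1,2 .
\]

For each $\varepsilon>0$, this set is non-empty when $s$ is small. Indeed, given $s_k\to0$, take $g_k$ and $\iota$ as in Lemma \ref{lem:zoom}. The hyperplane $\iota(U)$ has a splitting $\sigma$ with $\pi_i\iota=\iota P_i$. Since $P_i$ commutes with $a_s$, we get $g_k^{-1}\sigma\in\mathcal S(s_k,\varepsilon)$ for large $k$.

Next, there is $\varepsilon_0>0$ such that $\mathcal S(s,\varepsilon_0)$ never has more than one element. To see this, move $y_s$ by $G$ into a fixed compact set, and let $\sigma\in\mathcal S(s,\varepsilon)$ with $\varepsilon\leq\frac14$. Then $\|\Pi y_s-y_s\|_{y_s}\leq\frac12$. By Proposition \ref{prop:finite}, and since a wall has finitely many decompositions, $\sigma$ belongs to a fixed finite set. Also $\pi_1$ is injective on $\spn F$ and $\pi_2$ is injective on $E$. Counting dimensions, $W_1=\pi_1(\spn F)$ and $W_2=\pi_2(E)$, and these subspaces are $O(\varepsilon)$-close to $\spn F$ and $E$. Distinct splittings have distinct pairs $(W_1,W_2)$, so a small enough $\varepsilon_0$ works.

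We have $\mathcal S(s,\varepsilon_0/2)\subset\mathcal S(s',\varepsilon_0)$ when $s'/s$ is close to $1$. So for small $s$ the unique element of $\mathcal S(s,\varepsilon_0/2)$ is locally constant, hence equal to a fixed splitting $\sigma$. For each $\varepsilon$, this $\sigma$ lies in $\mathcal S(s,\varepsilon)$ when $s$ is small. In particular $\|\pi_2f\|_{y_s}\to0$ as $s\to0$.

Since $y_s$ decreases with $s$, the norm $\|\pi_2f\|_{y_s}$ cannot decrease as $s\to0$. So $\pi_2f=0$ and $F\subset F_1$. The two faces have the same dimension, hence they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
Item (1) follows from Proposition \ref{prop:finite}. A face of $\Omega$ of dimension $n-2$ corresponds to a face $F$ with $\dim F=N-2$, which has defect one by Lemma \ref{lem:defect}. By Proposition \ref{prop:faces} and Lemma \ref{lem:unique}, $F$ is a factor of a unique splitting, whose other factor is a ray. The wall is periodic, so its indecomposable factors are divisible by Fact \ref{fact:vey}. A join of divisible domains is divisible, and (2) follows.
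\end{proof}

\section{Walls in dimension four}\label{sec:cones}

From now on $n=4$, so $N=5$.

\subsection{Tetrahedra and cones}
A wall is a three-dimensional, decomposable, divisible domain. By Fact \ref{fact:vey} it is a tetrahedron or a cone, and in the second case its base is strictly convex with $C^1$ boundary. The stabiliser of a tetrahedron is virtually $\Z^3$.

Let $B$ be a cone, spanning the hyperplane $W$. Its two factors are the ray of its \emph{apex} $p$ and its three-dimensional \emph{base} $D$. The face $D^\perp$ is the ray of a form $\beta$, the \emph{base form} of $B$, which we normalise by $\beta(p)=1$. We have
\[
\Cb\cap\ker\beta=D,\qquad \ker\beta=\spn D\oplus L .
\]
The face $p^\perp$ is isomorphic to $D^*$. Its extreme rays are spanned by the forms $\tau_\xi$ that vanish on $p$, on $L$ and on an extreme vector $\xi\in D$. By Lemma \ref{lem:unique}, $B$ is determined by $p$, and also by $\beta$. The dual wall is a cone of $\Omega^*$ with apex $\beta$ and base form $p$.

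Let $\Gamma_B$ be the stabiliser of $B$. By Fact \ref{fact:vey} there is $g_B\in\R_{>0}\cdot\Gamma_B$ that is the identity on $\spn D$ and satisfies $g_Bp=\lambda p$ with $\lambda>1$. So $\Gamma_B$ is a central extension by $\Z$ of a group dividing $\PP(D)$, and that group is virtually a surface group. The homomorphism
\[
\gamma\mapsto\log\beta(\gamma p)-\tfrac13\log\big|\det\gamma|_{\spn D}\big|
\]
is non-trivial on the central $\Z$. Hence the extension is virtually a product. This proves Theorem \ref{thm:four}(1).

Proposition \ref{prop:faces} gives the following list, whose first entry is Theorem \ref{thm:four}(3).
\begin{itemize}
\item[(F1)] A face of dimension $3$ is the base of a cone or a facet of a tetrahedron.
\item[(F2)] An extreme vector whose dual face has dimension $3$ is the apex of a cone or a vertex of a tetrahedron.
\item[(F3)] A face $F$ with $\dim F\geq2$ and $\dim F^\perp\geq2$ is an edge of a tetrahedron.
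\end{itemize}

\begin{lemma}\label{lem:tetra}
Let $\Delta$ be a tetrahedron. If an element of $\Cd\smallsetminus\{0\}$ vanishes at a point of $\partial\Delta$, then its zero set in $\overline\Omega$ is a closed face of $\Delta$. Consequently:
\begin{enumerate}
\item a segment of $\partial\Omega$ that meets $\partial\Delta$ is contained in $\partial\Delta$;
\item a wall or a triangle whose boundary meets $\partial\Delta$ is contained in $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each partition of the four vertices into two non-empty sets gives a splitting. Let $\psi_j$ span the dual face of the facet opposite to the $j$-th vertex. By Lemma \ref{lem:split}(2), the dual of any face of $\Delta$ is generated by the $\psi_j$ that vanish on it. By the same lemma, the common zero set in $\overline\Omega$ of a non-empty proper subset of the $\psi_j$ is a closed face of $\Delta$. This proves the first assertion.

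Item (1) follows by considering a supporting hyperplane that contains the segment. For (2), note that any two points in the boundary of a wall or of a triangle are joined by a chain of boundary segments.
\end{proof}

Two walls that meet in $\Omega$ share a two-dimensional section, and hence some boundary points. So a tetrahedron meets no other wall.

\subsection{Crossing cones}
We say that two cones $B$ and $B'$ \emph{cross} if $\beta'(p)=0$. Crossing cones are distinct.

\begin{lemma}\label{lem:cross}
Crossing is a symmetric relation. Two distinct cones cross if and only if they meet. In that case their intersection is a periodic triangle, two of whose vertices are $p$ and $p'$.
\end{lemma}

\begin{proof}
Suppose that $\beta'(p)=0$, that is, $p\in D'$. Then $g_{B'}$ fixes $p$. So it preserves $B$, and it preserves $\beta$ because $\beta(p)=1$. Therefore $\beta(p')=\beta(g_{B'}p')=\lambda'\beta(p')$, and $\beta(p')=0$.

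The form $\beta'$ is extreme and lies in $p^\perp$, so $\beta'=\tau_\xi$ for some extreme $\xi\in D$. Then $\xi\in D\cap D'$ and $\xi\neq p'$. Since $D$ is strictly convex, $p$, $p'$ and $\xi$ are the vertices of a triangle. It lies in both cones, so it is their intersection. It is periodic by local finiteness.

Conversely, suppose that $B\neq B'$ meet. If $p\in W'$, then $p$ is an extreme vector of the closure of $B'$ other than $p'$. So $p\in D'$ and the cones cross.

Assume that $p\notin W'$. Then $W\cap W'$ is the graph $\{z+\mu(z)p\}$ of a linear form $\mu$ on $\spn D$, which is positive somewhere on $D$. The wall $g_B^kB'$ meets $W$ along the graph of $\lambda^k\mu$. If $\mu$ vanished at a point $z_0$ of the relative interior of $D$, these graphs would accumulate at $z_0+p\in C$, against Proposition \ref{prop:finite}. So $\mu$ is positive on the relative interior of $D$, and $B\cap B'$ projects homeomorphically onto the interior of $\PP(D)$. The group $\Gamma_B\cap\Gamma_{B'}$ then divides this plane domain and preserves $\ker\mu$. This contradicts the irreducibility in Fact \ref{fact:vey}.
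\end{proof}

\begin{lemma}\label{lem:three}
No three cones cross pairwise.
\end{lemma}

\begin{proof}
Suppose that $B$, $B'$ and $B''$ do. The space $T=\spn(p,p',p'')$ has dimension three and lies in $W\cap W'\cap W''$. The element $g_B$ fixes $p'$ and $p''$, so it preserves $B'$ and $B''$. It therefore preserves three distinct lines in the plane $V/T$, and acts on this plane as a scalar. The scalar is $1$, as one sees on the line $W/T$.

Hence $g_B$ is the identity on $V/W$, and so on $L$, and so on $\ker\beta$. For $y\in C$, the points $g_B^{-k}y$ then converge to $y-\beta(y)p$. Thus $\Cb\cap\ker\beta$ has dimension four. But this face is $D$, which has dimension three.
\end{proof}

Theorem \ref{thm:four}(2) is now proved. We will also need a function that controls the distance from a cone.

\begin{lemma}\label{lem:rho}
Let $B$ be a cone. The function $\rho_B(y)=\beta(y)\|p\|_y$ descends to $\Omega/\Gamma_B$, where its sublevel sets are compact.
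\end{lemma}

\begin{proof}
The function is continuous and invariant under $\R_{>0}\cdot\Gamma_B$. Let $\rho_B(y_k)$ be bounded. The projection $\Pi$ sends $C$ into $C\cap W$ and commutes with $\Gamma_B$. After translating and passing to a subsequence, we may assume that $\Pi y_k\to z\in C\cap W$. By Lemma \ref{lem:split}(5), we may also assume that $y_k\to y\in\Cb$.

Since $\beta(y_k)\to\beta(z)>0$, the norms $\|p\|_{y_k}$ are bounded. So $p\leq cy$ for some $c$. Suppose that $y\notin C$, and let $\varphi\in\Cd\smallsetminus\{0\}$ vanish at $y$. Then $\varphi\in p^\perp$, so $\varphi=\varphi\circ\Pi$ and $\varphi(z)=0$. This is impossible because $z\in C$.
\end{proof}

\section{Triangles}\label{sec:triangles}

\subsection{Frames}
A \emph{frame} of a triangle $S$ consists of vectors $x_0,x_1,x_2\in\Cb$ representing its vertices, together with forms $\varphi_0,\varphi_1,\varphi_2\in\Cd$ such that $\varphi_i(x_j)=\delta_{ij}$. The forms exist by Hahn--Banach. The \emph{centre} of the frame is $y=x_0+x_1+x_2\in C$. Conversely, any vectors and forms with these properties define a triangle.

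Since $x_i\leq y$ and $\varphi_i(y)=1$, the frames whose centre lies in a given compact subset of $C$ form a compact set. We say that $S_k\to S$ if suitable frames converge.

We call a triangle \emph{ordinary} if it is not contained in a tetrahedron.

\begin{lemma}\label{lem:clopen}
Let $S_k\to S$. If $S$ lies in a tetrahedron $\Delta$, then $S_k\subset\Delta$ for large $k$. If $S$ is ordinary, then so is $S_k$ for large $k$.
\end{lemma}

\begin{proof}
The second assertion follows from Proposition \ref{prop:finite}.

For the first, note that a triangle containing a ray at bounded distance from $\Delta$ is contained in $\Delta$, by Lemma \ref{lem:tetra}. Suppose that $S_k\not\subset\Delta$ for infinitely many $k$. Choose rays in these $S_k$ that converge to a ray of $S$. On each of them, let $z_k$ be the first point at Hilbert distance $1$ from $\Delta$. The length of the ray before $z_k$ tends to infinity.

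Translating by the stabiliser of $\Delta$, we may assume that $z_k$ converges. In the limit we get a triangle that contains a ray within distance $1$ of $\Delta$, and also a point at distance exactly $1$ from $\Delta$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:ordinary}
Let $S$ be an ordinary triangle with a frame, and let $\{i,j,k\}=\{0,1,2\}$.
\begin{enumerate}
\item The set $\Cb\cap\ker\varphi_j\cap\ker\varphi_k$ is the ray of $x_i$. The only elements of $\Cd$ that vanish at $x_j$ and $x_k$ are the multiples of $\varphi_i$. In particular $x_i$ and $\varphi_i$ are extreme.
\item If $\varphi_i$ vanishes at an extreme vector other than $x_j$ and $x_k$, then $\varphi_i$ is the base form of a cone.
\item If an extreme form other than $\varphi_j$ and $\varphi_k$ vanishes at $x_i$, then $x_i$ is the apex of a cone.
\item There is a constant $\kappa'$, independent of $S$ and of the frame, such that $\|v\|_y\leq\kappa'\max_i\varphi_i(v)$ for all $v\in\Cb$.
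\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tetra}, $\partial S$ meets the boundary of no tetrahedron.

If $\Cb\cap\ker\varphi_j\cap\ker\varphi_k$ had dimension at least $2$, then $\Cb\cap\ker\varphi_j$ would be a face of dimension $3$ with a face of dimension $2$. By (F1) it would be a facet of a tetrahedron. The second assertion of (1) follows in the same way from (F3).

In (2), the given vector is not in the span of $x_j$ and $x_k$, because this span meets $\Cb$ in the cone that they generate. So $\Cb\cap\ker\varphi_i$ has dimension $3$, and (F1) applies. Item (3) follows from (F2) by the dual argument.

By (1), the form $\varphi_0+\varphi_1+\varphi_2$ is positive on $\Cb\smallsetminus\{0\}$. By Lemma \ref{lem:clopen}, the frames of ordinary triangles form a compact set modulo $G$. Item (4) follows.
\end{proof}

The forms $\varphi_i$ of an ordinary triangle are thus the vertices of a triangle of $\Omega^*$. This dual triangle is again ordinary by Lemma \ref{lem:tetra}.

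\begin{defn}
An ordinary triangle is \emph{attached} to a cone $B$ if some $x_i$ is the apex of $B$ or some $\varphi_i$ is its base form. An ordinary triangle that is attached to no cone is \emph{isolated}.
\end{defn}

Both notions are preserved by duality, and so is the crossing relation.

\subsection{Attached triangles}

\begin{prop}\label{prop:hexagon}
Let $S$ be attached to a cone. Then all the cones to which $S$ is attached belong to one cluster, and each side of $S$ lies in the boundary of one of them.
\end{prop}

\begin{proof}
Arrange a frame of $S$ around a hexagon, in the cyclic order
\[
x_0,\ \varphi_1,\ x_2,\ \varphi_0,\ x_1,\ \varphi_2 .
\]
Consecutive entries pair to zero. Call an entry \emph{special} if it is the apex or the base form of a cone. The cones of two consecutive special entries cross.

Suppose first that two opposite entries are the apex and the base form of the same cone $B$. Then $S\subset B$. Every other entry is next to one of these two, so the proposition holds. From now on we assume that this does not happen.

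Suppose that $\varphi_0$ is the base form of a cone $B$, whose apex $p$ is then not $x_0$. The vector $x_2$ is an extreme vector of $D$. The form $\tau_{x_2}$ is extreme, vanishes at $x_2$, and is not $\varphi_0$. There are two cases.
\begin{itemize}
\item If $\tau_{x_2}\neq\varphi_1$, then $x_2$ is special by Lemma \ref{lem:ordinary}(3).
\item If $\tau_{x_2}=\varphi_1$, then $\varphi_1$ vanishes at $p$, which is neither $x_0$ nor $x_2$. So $\varphi_1$ is special by Lemma \ref{lem:ordinary}(2), and its cone crosses $B$.
\end{itemize}
The same argument applies in the other direction around the hexagon and, by duality, to special vertices. So from any special entry we reach the next one in at most two steps, and the two cones cross. This proves the first assertion.

Consider the side $[x_1,x_2]$. If $\varphi_0$ is special, this side lies in a base. Otherwise $x_1$ is special, say the apex of $B$. Then $\varphi_0$ is an extreme form in $x_1^\perp$, so $\varphi_0=\tau_\zeta$ for an extreme $\zeta\in D$. Since $\varphi_0$ is not special, Lemma \ref{lem:ordinary}(2) gives $\zeta=x_2$. Hence $[x_1,x_2]\subset\partial B$.
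\end{proof}

The following is the main step.

\begin{prop}\label{prop:open}
Let $S$ be attached to a cone $B$, and let $S_k\to S$. Then for large $k$ the triangle $S_k$ is attached to $B$ or to a cone that crosses $B$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:clopen}, we may assume that every $S_k$ is ordinary. To any frame we associate the non-negative numbers
\[
u_i=\varphi_i(p),\qquad v_i=\beta(x_i).
\]
The products $u_iv_i$ do not change when the frame is rescaled.

We number the vertices of $S$ so that $x_0$ is the apex of $B$ or $\varphi_0$ is its base form. In both cases $u_0v_0=1$ and $u_1v_1=u_2v_2=0$. So for the triangles $S_k$ we have
\begin{equation}\label{eq:products}
u_0v_0\to1,\qquad u_1v_1\to0,\qquad u_2v_2\to0 .
\end{equation}

We claim that $u_1v_2=u_2v_1=0$ for large $k$. By symmetry, suppose that $u_1v_2>0$ for infinitely many $k$. Rescale the frames of these $S_k$ so that $v_0=u_1=v_2=1$. By \eqref{eq:products},
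\[
(u_0,u_1,u_2)\to(1,1,0),\qquad(v_0,v_1,v_2)\to(1,0,1).
\]
The centres $y_k$ of the new frames satisfy $\beta(y_k)\to2$. By Lemma \ref{lem:ordinary}(4), the norms $\|p\|_{y_k}$ are bounded, and so $\rho_B(y_k)$ is bounded.

We translate by elements of $\R_{>0}\cdot\Gamma_B$ that fix $p$, and hence $\beta$. By Lemma \ref{lem:rho} we can arrange that the centres converge in $C$ along a subsequence. Passing to a limit, we obtain a frame of a triangle, which is ordinary by Lemma \ref{lem:clopen} and satisfies
\[
\varphi_0(p)=\varphi_1(p)=1,\quad\varphi_2(p)=0,\qquad
\beta(x_0)=\beta(x_2)=1,\quad\beta(x_1)=0 .
\]

The form $\varphi_2$ vanishes at the extreme vector $p$, which is neither $x_0$ nor $x_1$. By Lemma \ref{lem:ordinary}(2), it is the base form of a cone $B'$. The extreme form $\beta$ vanishes at $x_1$ and is neither $\varphi_0$ nor $\varphi_2$. By Lemma \ref{lem:ordinary}(3), $x_1$ is the apex of a cone $B''$. Now
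\[
\varphi_2(p)=\beta(x_1)=\varphi_2(x_1)=0,
\]
so $B$, $B'$ and $B''$ cross pairwise. This contradicts Lemma \ref{lem:three} and proves the claim.

Now fix a large $k$. If $u_1=u_2=0$, then $x_0$ is the apex of $B$ by Lemma \ref{lem:ordinary}(1). If $v_1=v_2=0$, then $\varphi_0$ is the base form of $B$ for the same reason. In the remaining case we may assume that $u_1>0$. The claim gives $v_2=0$, so that $v_1>0$, and then $u_2=0$. Thus $\varphi_2$ vanishes at $p$, while $\varphi_0$ and $\varphi_1$ do not. By Lemma \ref{lem:ordinary}(2), $\varphi_2$ is the base form of a cone, and this cone crosses $B$.
\end{proof}

By Lemma \ref{lem:clopen} and Proposition \ref{prop:open}, a limit of isolated triangles is isolated.

\subsection{Isolated triangles}

\begin{prop}\label{prop:isolated}
If $S$ is isolated and $S_k\to S$, then $S_k=S$ for large $k$.
\end{prop}

\begin{proof}
Suppose that $S_k\neq S$ for all $k$. We may assume that each $S_k$ is ordinary. Let the frames $(x_j^k,\varphi_i^k)$ converge to $(x_j,\varphi_i)$. For $i\neq j$ put
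\[
d_{ij}^k=\max\{\varphi_i(x_j^k),\ \varphi_i^k(x_j)\}.
\]
These six numbers tend to $0$. For each $k$ they are not all zero, by Lemma \ref{lem:ordinary}(1).

Given $t\in\R^3$ with $t_0+t_1+t_2=0$, rescale both frames by multiplying the $j$-th vector by $e^{t_j}$ and the $i$-th form by $e^{-t_i}$. This replaces $d_{ij}^k$ with $d_{ij}^k(t)=d_{ij}^ke^{t_j-t_i}$, and does not change $\varphi_i(x_i^k)$ or $\varphi_i^k(x_i)$.

The set of those $t$ for which all $d_{ij}^k(t)\leq1$ is a proper convex subset of the plane. Let $t^k$ be a point of its boundary nearest to the origin in the Euclidean metric. Then $r_k=|t^k|\to\infty$. After renumbering and passing to a subsequence, $d_{21}^k(t^k)=1$ for all $k$.

The linear form $t_1-t_2$ attains its maximum on the disc of radius $r_k$ at $t^k$. Each of the other five forms $t_j-t_i$ has a maximum on this disc that exceeds its value at $t^k$ by at least $cr_k$, for a fixed $c>0$. Hence $d_{ij}^k(t^k)\leq e^{-cr_k}\to0$ for $(i,j)\neq(2,1)$.

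Rescale both frames by $t^k$. All the pairings between the two frames are now bounded. By Lemma \ref{lem:ordinary}(4), each centre is bounded above by a fixed multiple of the other. So after translating by $G$ and passing to a subsequence, both frames converge. The limits are a frame $(\bar x_j,\bar\varphi_i)$ of an isolated triangle and a frame $(\bar x_j',\bar\varphi_i')$ of an ordinary triangle. They satisfy $\bar\varphi_i(\bar x_j')=0$ for $i\neq j$ and $(i,j)\neq(2,1)$, and
\[
\max\{\bar\varphi_2(\bar x_1'),\ \bar\varphi_2'(\bar x_1)\}=1 .
\]

By Lemma \ref{lem:ordinary}(1), $\bar x_2'$ is a multiple of $\bar x_2$. So the extreme vector $\bar x_1'$ is not a multiple of $\bar x_2$. By the last display it is not a multiple of $\bar x_1$ either. Since $\bar\varphi_0(\bar x_1')=0$, Lemma \ref{lem:ordinary}(2) shows that $\bar\varphi_0$ is a base form. This is impossible for an isolated triangle.
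\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}(4)]
If infinitely many isolated triangles met a compact set, a sequence of distinct ones would converge. The limit would be isolated, against Proposition \ref{prop:isolated}. So the isolated triangles form a locally finite family. Hence they are periodic and form finitely many orbits.

Any other triangle is contained in a tetrahedron or attached to a cone. In the first case its sides lie in the boundary of the tetrahedron. In the second case Proposition \ref{prop:hexagon} applies.
\end{proof}

\section{Segments and the fundamental group}\label{sec:segments}

\subsection{Segments}
We associate to each triangle $S$ an object $X(S)$, as follows.
\begin{itemize}
\item If $S$ is isolated, then $X(S)=S$.
\item If $S$ lies in a tetrahedron, then $X(S)$ is the cluster formed by that tetrahedron.
\item Otherwise, $X(S)$ is the cluster of the cones to which $S$ is attached.
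\end{itemize}
This assignment is $\Gamma$-equivariant. It is locally constant by Lemma \ref{lem:clopen} and Propositions \ref{prop:open} and \ref{prop:isolated}. By cocompactness there is therefore $\varepsilon>0$ with the following property: if frames of $S$ and $S'$ satisfy $\|x_i-x_i'\|_y\leq\varepsilon$ for all $i$, then $X(S)=X(S')$.

\begin{prop}\label{prop:segments}
Every segment of $\partial\Omega$ is contained in a limit of segments that lie either in the boundary of one isolated triangle, or in the boundaries of walls of one cluster.
\end{prop}

\begin{proof}
Let $F$ be the smallest face containing the segment. If $\dim F=3$, we conclude by (F1). Otherwise $F$ is generated by two vectors $a$ and $b$.

Fix $o\in C$, and apply Lemma \ref{lem:zoom} with $f=a+b$ and $E=\R o$. For each limit map $\iota$, the vectors $\iota(o)$, $\iota(a)$ and $\iota(b)$ are the vertices of a triangle. So we can choose triangles $S_s$, with vertices $x_0^s,x_1^s,x_2^s$, such that
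\[
\max\big\{\|x_0^s-so\|_{y_s},\ \|x_1^s-a\|_{y_s},\ \|x_2^s-b\|_{y_s}\big\}\to0\qquad\text{as }s\to0 .
\]

When $s$ is small and $s'/s$ is close to $1$, the vertices of $S_s$ and $S_{s'}$ are $\varepsilon$-close. Hence $X(S_s)$ is equal to a fixed $X$ for all small $s$. The side $[x_1^s,x_2^s]$ lies in the boundary of the triangle $X$, or of a wall of the cluster $X$. Since $\|\cdot\|_{y_1}\leq\|\cdot\|_{y_s}$, these sides converge to $[a,b]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:four}(5)]
The assertion on segments follows from Proposition \ref{prop:segments}.

Let $x$ be a point at which $\partial\Omega$ is not $C^1$. The forms that vanish at $x$ contain a non-trivial segment $I\subset\partial\Omega^*$. Apply Proposition \ref{prop:segments} to $I$ in $\Omega^*$. The cluster or isolated triangle that it provides is dual to a cluster or isolated triangle $X$ of $\Omega$.

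Each of the approximating segments vanishes at some point of the boundary of $X$, or of a wall of $X$. So $I$ vanishes at a point $z$ in the closure of $X$. The common zero set of $I$ in $\Cb$ is a face that contains $x$ and $z$, and its dual has dimension at least $2$. If this face is a ray, then $x=z$. Otherwise it is an edge of a tetrahedron by (F3). In both cases the conclusion holds.
\end{proof}

\subsection{The proof of Corollary \ref{cor:group}}
The collection $\mathcal H$ has finitely many conjugacy classes by Theorem \ref{thm:four}.

Let $A<\Gamma$ be isomorphic to $\Z^2$. We apply the flat torus theorem of Islam and Zimmer \cite{IZ1} to a maximal abelian subgroup containing $A$. It gives a triangle or a tetrahedron whose vertices are all fixed by $A$. If this simplex lies in a tetrahedron, then $A$ preserves that tetrahedron. If it is attached to a cone, then $A$ fixes the apex or the base form, and so preserves the cone. Otherwise it is an isolated triangle. This proves (1).

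If two distinct cones meet, their stabilisers share a copy of $\Z^2$ by Lemma \ref{lem:cross}. So $\Gamma$ is not hyperbolic relative to $\mathcal H$.

Suppose conversely that no two distinct cones meet. Let $\mathcal X$ be the family of all walls and isolated triangles. For each $X\in\mathcal X$, the boundary $\partial X$ is a union of closed faces of $\Omega$. For tetrahedra this is Lemma \ref{lem:tetra}. For an isolated triangle, the zero set of $\varphi_i$ in $\overline\Omega$ is a side, by Lemma \ref{lem:ordinary}(2). For a cone, the zero set of $\tau_\xi$ is $[p,\xi]$, since otherwise (F1) would make $\tau_\xi$ the base form of a crossing cone.

We claim that distinct members $X,X'\in\mathcal X$ have disjoint boundaries. By Lemma \ref{lem:tetra} we may assume that neither is a tetrahedron. If their boundaries meet, they share an extreme vector $z$, and $\dim z^\perp\geq2$.
\begin{itemize}
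\item If $\dim z^\perp=3$, then $z$ is the apex of a cone $B$ by (F2). It is not a vertex of an isolated triangle, and it does not lie in the base of any cone. So $X=X'=B$.
\item If $\dim z^\perp=2$, the extreme rays of $z^\perp$ are two of the $\varphi_i$ when $X$ is a triangle, and are $\beta$ and $\tau_z$ when $X$ is a cone. In both cases their zero sets in $\overline\Omega$ together span $X$. So $z$ determines $X$, and $X=X'$.
\end{itemize}

The stabiliser of $X\in\mathcal X$ acts cocompactly on $X$, and $\partial X$ is a union of faces. It therefore acts convex cocompactly on $\Omega$, with full orbital limit set $\partial X$. It is its own normaliser, because the normaliser preserves $\partial X$. By Theorem \ref{thm:four}(5), every segment of $\partial\Omega$ lies in some $\partial X$.

We conclude by Weisman's criterion \cite[Theorem 1.16]{W}. It concerns a collection of subgroups acting convex cocompactly on $\Omega$ and forming finitely many conjugacy classes. It states that $\Gamma$ is hyperbolic relative to the collection if these subgroups are self-normalising, and if their full orbital limit sets are pairwise disjoint and contain all the segments of $\partial\Omega$. \qed

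\end{document}
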